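\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{EXTENDING THE K\"AHLER--RICCI FLOW WITH FINITE INTEGRAL SCALAR CURVATURE
\footnote{2020 Mathematics Subject Classification. 53E30; 53E20.
\newline\indent Keywords: K\"ahler--Ricci flow, maximal existence time, scalar curvature, integral curvature, canonical bundle.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a K\"ahler--Ricci flow on a closed manifold of complex dimension $n$ extends past a finite time $T$ if its scalar curvature lies in $L^{n+1}$ of space-time. No bound on the Ricci curvature and no condition on the K\"ahler class is needed. We then determine exactly which nondecreasing functions of the scalar curvature give such a criterion, and we obtain sharp lower bounds for the rate of blow-up at a singular time.
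\end{abstract}

\section{Introduction}

Let $(M,J)$ be a closed complex manifold of complex dimension $n$. A smooth family of K\"ahler metrics $g(t)$ on $M$ is a K\"ahler--Ricci flow if
\[
\frac{\partial}{\partial t}g=-2\Ric .
\]
We write $R$ for the Riemannian scalar curvature, $d\mu$ for the volume element, and $\|R(t)\|_p$ for the norm of $R$ in $L^p(M,g(t))$.

Consider first any Ricci flow on a closed manifold of real dimension $N$, defined on a finite interval $[0,T)$. R. Hamilton \cite{Ha} showed that it extends past $T$ if its curvature tensor is bounded, and N. \v{S}e\v{s}um \cite{Se} showed that a bound on $\Ric$ is enough. B. Wang \cite{Wa} proved that it extends if the scale-invariant integral $\int_0^T\!\int_M|R|^{(N+2)/2}d\mu\,dt$ is finite and, in addition, $\Ric$ is bounded from below. G. Di Matteo \cite{DM} generalized this to mixed norms, again with a lower Ricci bound. Other criteria of this kind assume control of the Weyl tensor \cite{MC} or a Type I bound on the full curvature \cite{EMT,LS}.

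The integral form of the scalar curvature extension problem asks whether such additional hypotheses can be removed. For general Ricci flows they cannot. According to two recent preprints, bounded scalar curvature implies extension when $N=4$ \cite{O1}, but fails to do so in high dimensions \cite{O2}. For K\"ahler--Ricci flows, Z. Zhang \cite{ZZ} proved that bounded scalar curvature implies extension in every dimension. His argument needs pointwise control of the volume form, which an integral bound on $R$ does not directly provide. To our knowledge, the K\"ahler problem in arbitrary dimension has been open for every finite exponent. We solve it for the full range of exponents.

\begin{theorem}\label{main}
Let $g(t)$ be a K\"ahler--Ricci flow on a closed manifold $M$ of complex dimension $n$, on a finite time interval $[0,T)$. If
\[
\int_0^T\!\!\int_M|R|^\alpha\,d\mu\,dt<\infty
\]
for some $\alpha\ge n+1$, then the flow extends smoothly past $T$. More generally, it extends if $\int_0^T\|R(t)\|_p^q\,dt<\infty$ for some $n<p\le\infty$ and $1\le q<\infty$ with $\frac np+\frac1q\le1$.
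\end{theorem}

The power $R^{n+1}$ may be replaced by a function of slower growth, such as $R^{n+1}/\log R$. Write $R_+=\max(R,0)$.

\begin{theorem}\label{orlicz}
Let $g(t)$ be a K\"ahler--Ricci flow on a closed manifold $M$ of complex dimension $n$, on a finite time interval $[0,T)$. Let $\Psi:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing. If
\begin{itemize}
\item[(1)] $\int_1^\infty\Psi(Q)\,Q^{-n-2}\,dQ=\infty$,
\item[(2)] $\int_0^T\!\int_M\Psi(R_+)\,d\mu\,dt<\infty$,
\end{itemize}
then the flow extends smoothly past $T$.
\end{theorem}

When the flow does become singular, we can say how much scalar curvature it must produce.

\begin{theorem}\label{rate}
Let $g(t)$ be a K\"ahler--Ricci flow on a closed manifold $M$ of complex dimension $n$, with maximal existence time $T<\infty$. Let $n<p\le\infty$ and $\frac np+\frac1q=1$. Then there is $c>0$ such that
\begin{itemize}
\item[(1)] $\int_0^T\Vol_{g(t)}\{R(\cdot,t)\ge Q\}\,dt\ge c\,Q^{-n-1}$ for all large $Q$,
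\item[(2)] $\max_MR(\cdot,t)\ge c/(T-t)$ for all $t$ close to $T$,
\item[(3)] $\int_0^t\|R(t')\|_p^q\,dt'\ge c\log\frac1{T-t}$ for all $t$ close to $T$.
\end{itemize}
\end{theorem}

One example shows that all three theorems are sharp.

\medskip\noindent
\textbf{Example.} Let $g_0$ be the Fubini--Study metric on $\mathbb{CP}^n$ with $\Ric=\frac12g_0$, and let $V$ be its volume. Then $g(t)=(1-t)g_0$ has maximal time $T=1$, scalar curvature $n/(1-t)$ and volume $V(1-t)^n$. Hence
\[
\|R(t)\|_p=nV^{1/p}(1-t)^{\frac np-1},\qquad
\int_0^1\!\!\int_M\Psi(R)\,d\mu\,dt=Vn^{n+1}\int_n^\infty\Psi(Q)\,Q^{-n-2}\,dQ .
\]
So Theorem \ref{main} fails for $\alpha<n+1$, for $\frac np+\frac1q>1$, and at the endpoint $(p,q)=(n,\infty)$. Theorem \ref{orlicz} fails for every $\Psi$ that violates (1). All the rates in Theorem \ref{rate} are attained.

\medskip
Our strategy is the one that H.-W. Xu, F. Ye and E.-T. Zhao \cite{XYZ} used for the mean curvature flow; see also \cite{Wa}. They rescale at a maximum of the mean curvature, so that its critical space-time integral becomes small, and they contradict this by a mean value inequality. That inequality comes from Moser iteration and needs a bound on the full second fundamental form, which their extra hypotheses supply.

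We rescale at a maximum of $R$. The difficulty is that nothing then bounds the right side of $(\partial_t-\Delta)R=2|\Ric|^2$ pointwise. Our main estimate, Theorem \ref{mv}, is a mean value inequality that holds nevertheless. The Ricci form is the curvature of the canonical bundle, so $|\Ric|$ is controlled by the Hessian of a section of a power of that bundle wherever the section is not small. In Section 2 we produce such sections from an entropy formula on the canonical circle bundle. In Section 3 they play the role that the Ricci potential has in Perelman's estimate on Fano manifolds \cite{ST}.

\section{K\"ahler--Ricci flow with small average scalar curvature}

In this section $g(t)$ is a smooth K\"ahler--Ricci flow on $M\times[-\ell,0]$, and $x\in M$ is fixed. We show that if $R$ is small on average, then a bounded power of the canonical bundle has a bounded section that solves the heat equation and is not small at $(x,0)$.

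Put $\Box=\partial_t-\Delta$ and $\tau=-t$. Let $K(x,t;y,t')$, $t'<t$, be the heat kernel of the flow, and set
\[
K_\tau=K(x,0;\cdot,-\tau),\qquad d\nu_\tau=K_\tau\,d\mu_{g(-\tau)} .
\]
Then $\partial_\tau K_\tau=\Delta K_\tau-RK_\tau$, and $\nu_\tau$ is a probability measure that tends to the Dirac mass at $x$ as $\tau\to0$. Functions integrated against $\nu_\tau$ are evaluated at time $-\tau$. For smooth $\phi$ we have
\begin{equation}\label{duhamel}
\phi(x,0)=\int_M\phi\,d\nu_\tau+\int_0^\tau\!\!\int_M\Box\phi\,d\nu_\sigma\,d\sigma .
\end{equation}
We also use the standard fact that the pointed Nash entropy tends to zero at small scales (see \cite{HN,Ba}):
\begin{equation}\label{nash}
-\int_M\log K_\tau\,d\nu_\tau=n\log(4\pi e\tau)+o(1)\qquad(\tau\to0).
\end{equation}
Fix $a\ge0$ with $R+a\ge0$ on $M\times[-\ell,0]$. As in \cite{BZ}, we integrate $\Box R=2|\Ric|^2$ against the heat kernel. This gives
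\begin{equation}\label{b}
b(\tau):=\int_M(R+a)\,d\nu_\tau\ge0,\qquad b'(\tau)=-2\int_M|\Ric|^2d\nu_\tau .
\end{equation}

Let $P\to M$ be the circle bundle of real rays in the canonical bundle. It does not depend on $t$. In a holomorphic chart, let $\theta$ be the argument relative to $dz^1\wedge\dots\wedge dz^n$, and put
\[
\psi=-\log\det(g_{k\bar l}),\qquad \gamma=-\tfrac12\,d\psi\circ J .
\]
The form $d\theta+\gamma$ is globally defined on $P$; it is the Levi-Civita connection. Its curvature $d\gamma$ is the Ricci form $\rho=\Ric(J\cdot,\cdot)$. From now on indices are real and norms are tensor norms, so $|\rho|=|\Ric|$. Since $\partial_t\psi=R$, the contracted Bianchi identity gives
\begin{equation}\label{ym}
\partial_t\gamma_j=-\tfrac12(dR\circ J)_j=\nabla^i\rho_{ij}.
\end{equation}

Let $D_j=\nabla_j-\gamma_j\partial_\theta$ be the horizontal covariant derivative on $P$. We write $\Delta=D^iD_i$, $\Box=\partial_t-\Delta$ and $f_\theta=\partial_\theta f$. On functions pulled back from $M$ this agrees with the earlier notation. The operator $D$ commutes with $\partial_\theta$ and with the average over the fibres, which we denote by $\av$. Hence we may integrate by parts with respect to $d\bar\mu=d\mu\,d\theta/2\pi$.

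A complex function $s$ on $P$ has \emph{weight} $m\in\mathbb Z$ if $s_\theta=-\sqrt{-1}\,ms$. Such functions are the sections of the $m$-th power of the canonical bundle, and $|s|$, $|Ds|$, $|D^2s|$ are then functions on $M$. On functions of a fixed weight, $\Delta$ is the connection Laplacian, so the heat equation is strictly parabolic.

We begin with the evolution equations. Bochner formulas of this type are familiar in sub-Riemannian geometry; see \cite{BG}.

\begin{lemma}\label{bochner}
Every smooth function $f$ on $P\times[-\ell,0]$ satisfies
\begin{gather}
D_iD_jf-D_jD_if=-\rho_{ij}f_\theta,\label{c1}\\
D^iD_jD_if=D_j\Delta f+\Ric_{ij}D^if-\rho_{ij}D^if_\theta,\label{c2}\\
\Box|Df|^2=2\re\langle D\Box f,Df\rangle-2|D^2f|^2+4\re\big(\rho_{ij}D^if_\theta\,\overline{D^jf}\big).\label{c3}
\end{gather}
If $s$ has weight $m\ge1$ and $\Box s=0$, then $\Box|s|^2=-2|Ds|^2$ and
\begin{equation}\label{c4}
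\Box|Ds|^2\le-2|D^2s|^2+4m|\Ric||Ds|^2,\qquad |D^2s|^2\ge\frac{m^2}4|\Ric|^2|s|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $[D_i,D_j]=[\nabla_i,\nabla_j]-\rho_{ij}\partial_\theta$, which gives \eqref{c1} and \eqref{c2}. Together they yield
\[
\Delta D_jf=D_j\Delta f+\Ric_{ij}D^if-2\rho_{ij}D^if_\theta-(\nabla^i\rho_{ij})f_\theta .
\]
By \eqref{ym}, $\partial_tD_jf=D_j\partial_tf-(\nabla^i\rho_{ij})f_\theta$. Therefore
\[
\Box D_jf=D_j\Box f-\Ric_{ij}D^if+2\rho_{ij}D^if_\theta .
\]
In $\Box|Df|^2$ the Ricci term cancels against $\partial_tg^{ij}=2\Ric^{ij}$. This proves \eqref{c3} and the first inequality in \eqref{c4}. For the second, bound $D^2s$ below by its antisymmetric part and use \eqref{c1}. The formula for $\Box|s|^2$ is the product rule.
\end{proof}

The next gradient estimate involves only the scalar curvature.

\begin{lemma}\label{grad}
Let $s$ have weight $m\ge1$, with $\Box s=0$ on $[-\ell,0]$ and $|s|<1$ at time $-\ell$. Then $|s|<1$ at all times, and
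\[
|Ds|^2\le\frac1{t+\ell}+2m^2(R+a)\qquad\text{for }-\ell<t\le0 .
\]
\end{lemma}

\begin{proof}
The function $h=1-|s|^2$ satisfies $\Box h=2|Ds|^2$, so it stays positive. For $G=|Ds|^2/h$ we compute
\[
\Box G=\frac{\Box|Ds|^2}{h}-2G^2+\frac{2\langle\nabla|Ds|^2,\nabla h\rangle}{h^2}-\frac{2|Ds|^2|\nabla h|^2}{h^3}.
\]
The third term is at most $2|D^2s|^2/h+2|Ds|^2|\nabla h|^2/h^3$. By \eqref{c4},
\[
\Box G\le4m|\Ric|G-2G^2\le4m^2|\Ric|^2-G^2 .
\]
Thus $Z=G-2m^2(R+a)$ satisfies $\Box Z\le-G^2$. Since $Z\le G$, we have $\Box Z\le-Z^2$ wherever $Z>0$. The maximum principle gives $Z\le1/(t+\ell)$, and $|Ds|^2\le G$.
\end{proof}

We now carry Perelman's computation of the $\mathcal F$-functional \cite{Pe} over to $P$. The terms that mix horizontal and vertical derivatives cancel.

\begin{lemma}\label{entropy}
Let $u=e^{-f}$ be a smooth positive solution of $\partial_\tau u=\Delta u-Ru$ on $P$ with $\int_Pu\,d\bar\mu=1$. Put
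\[
\mathcal S=\int_Pfu\,d\bar\mu,\qquad \mathcal F=\int_P(R+|Df|^2)\,u\,d\bar\mu .
\]
Then
\begin{equation}\label{F}
\frac{d\mathcal S}{d\tau}=\mathcal F,\qquad
\frac{d\mathcal F}{d\tau}\le-\frac{\mathcal F^2}{n}+\frac32\int_P|\Ric|^2f_\theta^2\,u\,d\bar\mu .
\end{equation}
\end{lemma}

\begin{proof}
In this proof all integrals are over $P$ with respect to $u\,d\bar\mu$. For any smooth $\phi$ we have $\frac d{dt}\int\phi=\int\Box\phi$. Also $\Box f=-w$, where $w=2\Delta f-|Df|^2+R$. Since $\int\Delta f=\int|Df|^2$, we get
\[
\mathcal F=\int w=\int(R+\Delta f).
\]
This proves the first formula.

Write $B_{ij}=D_iD_jf$. By \eqref{c2} and the contracted Bianchi identity,
\[
\tfrac12D_jw=(D^i-D^if)(B_{ji}+\Ric_{ij})+\rho_{ij}D^if_\theta .
\]
Multiply by $-4D^jf$ and integrate by parts:
\[
-2\int\langle Dw,Df\rangle=4\int(B_{ji}+\Ric_{ij})B^{ij}-4\int\rho_{ij}D^if_\theta D^jf .
\]
The last term cancels the last term of \eqref{c3}. Hence
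\[
\frac{d\mathcal F}{dt}=\int\Big(2|\Ric|^2+4\langle\Ric,B\rangle+4B_{ji}B^{ij}-2|B|^2\Big).
\]
By \eqref{c1}, $B=B^{\rm sym}-\frac12f_\theta\rho$, where $B^{\rm sym}$ is the symmetric part. So
\[
\frac{d\mathcal F}{dt}=2\int|\Ric+B^{\rm sym}|^2-\frac32\int|\Ric|^2f_\theta^2 .
\]
The trace of $\Ric+B^{\rm sym}$ is $R+\Delta f$, and the real dimension is $2n$. The Cauchy--Schwarz inequality gives $\mathcal F^2\le2n\int|\Ric+B^{\rm sym}|^2$, which completes the proof.
\end{proof}

Lemma \ref{entropy} says that entropy on $P$ grows hardly faster than on $\mathbb R^{2n}$. If the flow is noncollapsed, the base $M$ already uses all but a bounded amount of this growth. So heat that starts concentrated in a fibre cannot become uniformly distributed along the fibres. This resembles the way volume comparison bounds the fundamental group in \cite{An}, and it gives the sections we need.

\begin{theorem}\label{section}
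For each $n$ and $A\ge1$ there are an integer $m_0\ge1$ and a number $\eta>0$, depending only on $n$ and $A$, with the following property. Suppose that
\[
K_\ell\le A\ell^{-n}\quad\text{on }M,\qquad\int_0^\ell b(\tau)\,d\tau\le\eta .
\]
Then for some $1\le m\le m_0$ there is a smooth solution $s$ of $\Box s=0$ on $P\times[-\ell,0]$, of weight $m$, such that
\[
|s|<1,\qquad |s|(x,0)\ge\frac1{4m_0}.
\]
\end{theorem}

\begin{proof}
Choose a positive trigonometric polynomial $\beta(\theta)$ with
\[
\av\beta=1,\qquad \av(\beta\log\beta)\ge2+\log A+n\log(4\pi e).
\]
The mean of $1$ and a Fej\'er kernel of high order will do. Let $m_0$ be the degree of $\beta$, and put $L=\max|\beta'|/\beta$ and $\eta=L^{-2}$.

Take a cutoff function $0\le\chi\le1$ that is supported in a holomorphic chart and equals $1$ near $x$. Then $v_0=\chi\beta(\theta)+1-\chi$ is a smooth positive function on $P$ with $\av v_0=1$ and $|\partial_\theta v_0|\le Lv_0$. For small $\tau_0>0$, solve
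\[
\partial_\tau u=\Delta u-Ru\quad(\tau_0\le\tau\le\ell),\qquad u(\tau_0)=K_{\tau_0}v_0 .
\]
This is done separately in each weight $-m_0,\dots,m_0$. The component of weight zero is $\av u=K_\tau$. The weak maximum principle holds on the compact manifold $P$. Applied to the solutions $u-(\min v_0)K_\tau$ and $Lu\pm u_\theta$, it shows that $u=e^{-f}$ is positive and $|f_\theta|\le L$.

Below, $C_*$ denotes constants that may depend on the flow and on $v_0$, but not on $\tau_0$. The symbol $o(1)$ refers to $\tau_0\to0$.

\smallskip
\emph{Step 1: the initial values.} Apply Lemma \ref{entropy} to the solution $K_\tau$, which does not depend on $\theta$. Its functional $\mathcal F_K$ satisfies $\mathcal F_K'\le-\mathcal F_K^2/n$ on $(0,\ell]$, so $\mathcal F_K\le n/\tau$. Since $\av v_0=1$ and $\av Dv_0=0$, the functional of $u$ satisfies
\[
\mathcal F(\tau_0)=\mathcal F_K(\tau_0)+\int_M\av\frac{|Dv_0|^2}{v_0}\,d\nu_{\tau_0}\le\frac n{\tau_0}+C_* .
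\]
By \eqref{nash},
\begin{equation}\label{S0}
\mathcal S(\tau_0)=n\log(4\pi e\tau_0)-\av(\beta\log\beta)+o(1).
\end{equation}

\smallskip
\emph{Step 2: the growth of entropy.} By \eqref{F} and \eqref{b}, $\mathcal F'\le-\mathcal F^2/n+\frac34L^2|b'|$. Hence
\[
(\tau^2\mathcal F-n\tau)'\le-\frac1n(\tau\mathcal F-n)^2+\frac34L^2\tau^2|b'|\le\frac34L^2\tau^2|b'| ,
\]
and by Step 1,
\[
\mathcal F(\tau)\le\frac n\tau+\frac{C_*\tau_0^2}{\tau^2}+\frac{3L^2}{4\tau^2}\int_0^\tau\sigma^2|b'(\sigma)|\,d\sigma .
\]
Integrate over $[\tau_0,\ell]$. Since $\int_0^\ell\sigma|b'|\,d\sigma=\int_0^\ell b\,d\sigma-\ell b(\ell)\le L^{-2}$, we obtain from \eqref{S0}
\begin{equation}\label{S1}
\mathcal S(\ell)\le n\log(4\pi e\ell)-\av(\beta\log\beta)+\frac34+o(1)\le n\log\ell-\log A-1
\end{equation}
for all small $\tau_0$.

\smallskip
\emph{Step 3: a large Fourier component.} Write $u(\ell)=K_\ell v$, so that $v>0$ and $\av v=1$. The bound on $K_\ell$ and \eqref{S1} give
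\[
\int_M\av(v\log v)\,d\nu_\ell=-\int_M\log K_\ell\,d\nu_\ell-\mathcal S(\ell)\ge1 .
\]
For $1\le m\le m_0$ let $v^{(m)}$ be the component of $v$ of weight $-m$. Then $|v^{(m)}|\le\av v=1$. By $\log v\le v-1$ and Parseval's identity,
\[
\av(v\log v)\le\av(v^2)-1=2\sum_{m=1}^{m_0}|v^{(m)}|^2\le2\sum_{m=1}^{m_0}|v^{(m)}| .
\]
So $\int_M|v^{(m)}|\,d\nu_\ell\ge1/(2m_0)$ for some $m$.

\smallskip
\emph{Step 4: duality.} Put $\kappa=1/(8m_0)$. Let $s$ be the solution of $\Box s=0$, of weight $m$, with
\[
s(\cdot,-\ell)=\overline{v^{(m)}}\,\big(|v^{(m)}|^2+\kappa^2\big)^{-1/2}.
\]
Then $|s|<1$. The integral $\int_Psu\,d\bar\mu$ is constant in time, so
\[
\int_M|s|\,d\nu_{\tau_0}\ge\Big|\int_Psu\,d\bar\mu\Big|
=\int_M\frac{|v^{(m)}|^2}{(|v^{(m)}|^2+\kappa^2)^{1/2}}\,d\nu_\ell\ge\frac1{2m_0}-\kappa=\frac3{8m_0}.
\]
By Lemma \ref{grad}, $|Ds|^2\le C_*$ on $[-\ell/2,0]$. Applying \eqref{duhamel} to $|s|^2$, we find
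\[
|s|^2(x,0)\ge\int_M|s|^2d\nu_{\tau_0}-2C_*\tau_0\ge\frac9{64m_0^2}-2C_*\tau_0 .
\]
This is at least $1/(16m_0^2)$ when $\tau_0$ is small.
\end{proof}

\section{K\"ahler--Ricci flow with finite total scalar curvature}

In this section we establish the mean value inequality and deduce Theorems \ref{main}--\ref{rate}. We need two known results. The first is due to Z. Zhang \cite{ZZ}.

\begin{lemma}\label{zz}
If a K\"ahler--Ricci flow on a closed manifold has maximal existence time $T<\infty$, then $\sup_{M\times[0,T)}R=\infty$.
\end{lemma}

The second is a consequence of Perelman's entropy monotonicity. It requires no curvature assumption; see Q. S. Zhang \cite{QZ}, and also \cite[Theorem 7.1]{Ba}.

\begin{lemma}\label{hk}
For a Ricci flow on a closed manifold of real dimension $2n$, on a finite interval $[0,T)$, there is $A\ge1$, depending only on $g(0)$ and $T$, such that
\[
K(x,t;y,t')\le A(t-t')^{-n}\qquad\text{for all }x,y\in M,\quad 0\le t'<t<T .
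\]
\end{lemma}

The following estimate takes the place of the Moser iteration in \cite{XYZ}. It says that a maximum of $R$ cannot be a thin spike.

\begin{theorem}\label{mv}
For each $n$ and $A\ge1$ there is $\varepsilon=\varepsilon(n,A)\in(0,1)$ with the following property. Let $g(t)$, $t\in[-1/\varepsilon,0]$, be a K\"ahler--Ricci flow on a closed manifold $M$ of complex dimension $n$. Let $x\in M$ and $0<\delta\le\varepsilon$. Suppose that
\begin{itemize}
\item[(1)] $R\ge-\varepsilon$ everywhere, and $K_\tau\le A\tau^{-n}$ for $0<\tau\le1/\varepsilon$,
\item[(2)] $R\le1$ on $M\times[-\delta,0]$, and $R(x,0)=1$.
\end{itemize}
Then $\int_MR\,d\nu_\delta>\varepsilon$.
\end{theorem}

\begin{proof}
Take $m_0$ and $\eta$ from Theorem \ref{section}, and put $\ell=256m_0^2$. Choose $\varepsilon>0$ with
\begin{equation}\label{eps}
\varepsilon\le\frac1\ell,\qquad2\varepsilon(1+\ell)\le\eta,\qquad18\varepsilon+103m_0\sqrt\varepsilon<\frac1{32m_0^2}.
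\end{equation}
Suppose that $\int_MR\,d\nu_\delta\le\varepsilon$. Take $a=\varepsilon$ and write $\bar R=R+\varepsilon$. By \eqref{b} the function $b$ is nonincreasing. So $b\le2$ on $[0,\delta]$ and $b\le2\varepsilon$ on $[\delta,\ell]$, and therefore $\int_0^\ell b\,d\tau\le\eta$.

Let $s$ be the solution of weight $m$ given by Theorem \ref{section}. On $M\times[-\delta,0]$ we have $0\le\bar R\le2$, and Lemma \ref{grad} gives
\begin{equation}\label{Ds}
|Ds|^2\le\frac2\ell+2m^2\bar R\le5m^2 .
\end{equation}
Consider the function
\[
\Phi=\bar R\,|s|^2+\frac4{m^2}|Ds|^2 .
\]
Since $\bar R\ge0$ and $|s|<1$,
\[
\Box(\bar R|s|^2)=2|\Ric|^2|s|^2-2\bar R|Ds|^2-2\langle\nabla R,\nabla|s|^2\rangle\le2|\Ric|^2|s|^2+4|\nabla R||Ds| .
\]
By \eqref{c4},
\[
\frac4{m^2}\Box|Ds|^2\le-2|\Ric|^2|s|^2+\frac{16}m|\Ric||Ds|^2 .
\]
The terms quadratic in $\Ric$ cancel. Using \eqref{Ds}, we are left with
\begin{equation}\label{Phi}
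\Box\Phi\le9m|\nabla R|+80m|\Ric|\qquad\text{on }M\times[-\delta,0].
\end{equation}

Both terms on the right are controlled in $L^2$. By \eqref{b},
\[
\int_0^\delta\!\!\int_M|\Ric|^2d\nu_\tau\,d\tau\le\frac{b(0)}2\le1 .
\]
Since $\Box\bar R^2=4\bar R|\Ric|^2-2|\nabla R|^2$, formula \eqref{duhamel} gives
\[
2\int_0^\delta\!\!\int_M|\nabla R|^2d\nu_\tau\,d\tau\le\int_M\bar R^2d\nu_\delta+4\int_0^\delta\!\!\int_M\bar R|\Ric|^2d\nu_\tau\,d\tau\le12 .
\]
By \eqref{Phi} and the Cauchy--Schwarz inequality,
\[
\int_0^\delta\!\!\int_M\Box\Phi\,d\nu_\tau\,d\tau\le(9\sqrt6+80)\,m\sqrt\delta\le103m_0\sqrt\varepsilon .
\]
The first inequality in \eqref{Ds} gives $\int_M\Phi\,d\nu_\delta\le9b(\delta)+8/\ell\le18\varepsilon+1/(32m_0^2)$. Applying \eqref{duhamel} to $\Phi$, we conclude that
\[
\frac1{16m_0^2}\le|s|^2(x,0)\le\Phi(x,0)\le\frac1{32m_0^2}+18\varepsilon+103m_0\sqrt\varepsilon .
\]
This contradicts \eqref{eps}.
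\end{proof}

For the rest of the paper, let $g(t)$ be a K\"ahler--Ricci flow on $M$ with maximal existence time $T<\infty$. Take $A$ from Lemma \ref{hk} and $\varepsilon=\varepsilon(n,A)$ from Theorem \ref{mv}. Write $R_{\max}(t)=\max_MR(\cdot,t)$. The minimum of $R$ is nondecreasing, so we can fix $\Lambda_0\ge1$ with
\[
R\ge-\varepsilon\Lambda_0\ \text{ on }M\times[0,T),\qquad
\Lambda_0\ge\frac2{\varepsilon T},\qquad
\Lambda_0>\max_{[0,T/2]}R_{\max}.
\]
Suppose that
\begin{equation}\label{hyp}
R(x,t_*)=\Lambda\ge\Lambda_0,\qquad0<\sigma\le\frac\varepsilon\Lambda,\qquad R\le\Lambda\ \text{ on }M\times[t_*-\sigma,t_*].
\end{equation}
Then $t_*>T/2$, and the rescaled flow $\Lambda g(t_*+t/\Lambda)$ is defined for $t\in[-1/\varepsilon,0]$. The bound in Lemma \ref{hk} is scale invariant. So the rescaled flow satisfies the hypotheses of Theorem \ref{mv} with $\delta=\Lambda\sigma$. Scaling back, we see that \eqref{hyp} implies
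\begin{equation}\label{concl}
\int_MR(y,t_*-\sigma)\,K(x,t_*;y,t_*-\sigma)\,d\mu_{g(t_*-\sigma)}(y)>\varepsilon\Lambda .
\end{equation}

By Lemma \ref{zz}, for each $\Lambda\ge\Lambda_0$ there is a first time $t_\Lambda<T$ with $R_{\max}(t_\Lambda)=\Lambda$. Put
\[
I_\Lambda=\Big(t_\Lambda-\frac\varepsilon\Lambda,\ t_\Lambda-\frac\varepsilon{2\Lambda}\Big)\subset(0,T).
\]
This interval has length $\varepsilon/(2\Lambda)$. Since $t_{2\Lambda}>t_\Lambda$, the interval $I_{2\Lambda}$ lies to the right of $I_\Lambda$.

\begin{lemma}\label{conc}
There is $c_1=c_1(n,A)>0$ such that for all $\Lambda\ge\Lambda_0$ and $t\in I_\Lambda$,
\begin{equation}\label{vol}
\Vol_{g(t)}\{R(\cdot,t)\ge\varepsilon\Lambda/2\}\ge c_1\Lambda^{-n}.
\end{equation}
If $n<p\le\infty$, $1\le q<\infty$ and $\frac np+\frac1q\le1$, there is $c_2=c_2(n,A,p,q)>0$ such that
\begin{equation}\label{quantum}
\int_{I_\Lambda}\|R(t)\|_p^q\,dt\ge c_2\qquad\text{for all }\Lambda\ge\Lambda_0 .
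\end{equation}
\end{lemma}

\begin{proof}
Choose $x$ with $R(x,t_\Lambda)=\Lambda$. Then \eqref{hyp} holds with $t_*=t_\Lambda$ and $\sigma=t_\Lambda-t$. Let $\Omega$ be the set in \eqref{vol}. We have $R\le\Lambda$ on $\Omega$ and $R<\varepsilon\Lambda/2$ outside it. By \eqref{concl} and Lemma \ref{hk},
\[
\varepsilon\Lambda<\frac{\varepsilon\Lambda}2+\Lambda A\sigma^{-n}\Vol_{g(t)}(\Omega).
\]
Since $\sigma>\varepsilon/(2\Lambda)$, this proves \eqref{vol} with $c_1=(\varepsilon/2)^{n+1}/A$.

It follows that $\|R(t)\|_p\ge\frac\varepsilon2c_1^{1/p}\Lambda^{1-n/p}$ on $I_\Lambda$. So the integral in \eqref{quantum} is at least $c_2\Lambda^{q(1-n/p)-1}$. The exponent is nonnegative and $\Lambda\ge1$.
\end{proof}

The three theorems now follow.

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is the case $p=q=\alpha$ of the second. Suppose that the flow does not extend, so that $T$ is the maximal existence time. The function $\|R(t)\|_p^q$ is integrable on $[0,T)$, and the length of $I_\Lambda$ tends to zero. Hence
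\[
\lim_{\Lambda\to\infty}\int_{I_\Lambda}\|R(t)\|_p^q\,dt=0 .
\]
This contradicts \eqref{quantum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orlicz}]
Suppose again that $T$ is maximal, and put $Q_0=\varepsilon\Lambda_0/2$. For $Q\ge Q_0$, integrate \eqref{vol} over $I_\Lambda$ with $\Lambda=2Q/\varepsilon$. This gives
\begin{equation}\label{distr}
\int_0^T\Vol_{g(t)}\{R(\cdot,t)\ge Q\}\,dt\ge c_3\,Q^{-n-1},
\end{equation}
where $c_3=c_3(n,A)>0$. Using Tonelli's theorem twice, we obtain
\[
\int_0^T\!\!\int_M\Psi(R_+)\,d\mu\,dt\ge c_3\int_{Q_0}^\infty Q^{-n-1}\,d\Psi(Q)
=(n+1)c_3\int_{Q_0}^\infty\frac{\Psi(Q)-\Psi(Q_0)}{Q^{n+2}}\,dQ .
\]
The right side is infinite by hypothesis (1). This contradicts hypothesis (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Assertion (1) is \eqref{distr}.

To prove assertion (2), fix $t<T$ and put $\Lambda=\max(\Lambda_0,R_{\max}(t)/\varepsilon)$. Then $\Lambda>R_{\max}(t)$. By Lemma \ref{zz} there is a first time $t_*\in(t,T)$ with $R_{\max}(t_*)=\Lambda$. If $t_*-t\le\varepsilon/\Lambda$, then \eqref{hyp} holds with $\sigma=t_*-t$ at a maximum point of $R(\cdot,t_*)$. In that case \eqref{concl} gives $R_{\max}(t)>\varepsilon\Lambda$, contrary to the definition of $\Lambda$. Hence $T-t>\varepsilon/\Lambda$. When $T-t\le\varepsilon/\Lambda_0$, this forces $\Lambda>\Lambda_0$, and so
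\[
R_{\max}(t)=\varepsilon\Lambda>\frac{\varepsilon^2}{T-t}.
\]

To prove assertion (3), consider the numbers $\Lambda=2^k\Lambda_0$, $k\ge0$, that do not exceed $R_{\max}(t)$. Their intervals $I_\Lambda$ are disjoint and lie in $[0,t]$. By \eqref{quantum} and assertion (2), for $t$ close to $T$,
\[
\int_0^t\|R(t')\|_p^q\,dt'\ge c_2\log_2\frac{\varepsilon^2}{\Lambda_0(T-t)}\ge c_2\log\frac1{T-t}. \qedhere
\]
\end{proof}

The Example shows that a bound on $\|R(t)\|_n$ does not prevent a singularity, but there the whole manifold shrinks to a point. We close with a question about this endpoint.

\medskip\noindent
\textbf{Open question.} Suppose that a K\"ahler--Ricci flow on a closed connected manifold has maximal time $T<\infty$ and $\sup_{t<T}\|R(t)\|_n<\infty$. Must $M$ be Fano, with initial K\"ahler class proportional to $c_1(M)$?

\end{document}
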